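\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ratto}{\dashrightarrow}

\begin{document}
\title{Rational curves on very general pullbacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Pull back a family of $r$-dimensional complex projective varieties
  over $\P^m$ to a very general rational curve of degree $d\ge r+2$.
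  We prove that every rational curve on the pullback lies in a fiber
  or in a pseudosection of the original family, whatever its degree
  over the base.  Thus the converse of the Graber--Harris--Starr
  theorem survives all rational base changes at once.  For abelian
  varieties without constant part, $d\ge3$ suffices in every
  dimension, and the Mordell--Weil group grows in no rational
  extension.  Both results follow from sharp genus bounds.
\end{abstract}

\maketitle

\section{Introduction}
Work over $\C$, write $P=\P^m$ with $m\ge1$, and consider a surjective
morphism $\pi:X\to P$ from a projective variety of dimension $m+r$.  A
\emph{pseudosection} of $\pi$ is a subvariety of $X$ which dominates
$P$ with rationally connected general fiber.  (A singular variety is
called rationally connected if its smooth projective models are.)  By
the theorem of Graber, Harris, and Starr \cite{GHS}, a pseudosection
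produces sections over curves in $P$.  Graber, Harris, Mazur, and
Starr \cite{GHMS} proved the converse: if there is a section over a
very general member of a suitable family of curves, then there is a
pseudosection.

A fibration over $\P^1$ with no section may well acquire one after a
base change $\P^1\to\P^1$, and the degree of the base change may be
arbitrarily large.  We ask whether the converse remains true when all
such base changes are allowed.  We have not seen the question posed in
this generality, and we answer it affirmatively.

Let $M_d$ be the variety of morphisms $f:\P^1\to P$ of degree $d\ge1$,
and put $X_f=X\times_{P,f}\P^1$.  A \emph{multisection} of $X_f$ is a
smooth connected projective curve $C$ with a finite morphism
$p:C\to\P^1$ and a morphism $u:C\to X$ such that $\pi u=fp$.  We always
write $g$ for the genus of $C$ and $e$ for the degree of $p$.

Fix an integer $c$ with $0\le c\le d$.  A statement holds for
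\emph{$c$-general} $f$ if it holds outside countably many closed
subvarieties of $M_d$ of codimension $>c$.  The case $c=0$ is that of
very general $f$.

\begin{thm}\label{thm:main}
  For $c$-general $f\in M_d$, the following holds for every
  multisection of $X_f$ with
  \begin{equation}\label{eq:main}
    2g-2<(d-c-r-2)e.
  \end{equation}
  The curve $u(C)$ lies in a subvariety $Y\subseteq X$ which has a
  dominant rational map $Y\ratto W\times P$ over $P$, with $W$ not
  uniruled and with rationally connected general fiber.  In
  particular, $\pi$ has a pseudosection.  If $g=0$, then $u(C)$ itself
  lies in a pseudosection.
\end{thm}

Here $W$ may be a point.  If $f$ is very general and $d\ge r+2$, then
\eqref{eq:main} holds for $g=0$ and every $e$.  So each rational curve
on $X_f$ lies in a fiber or in the pullback of a pseudosection.  For
instance, suppose that an $r$-dimensional projective variety over
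$\C(y)$ has no rational point, and substitute $y=f(t)$ with $f$ very
general of degree at least $r+2$.  The resulting variety has no point
over any finite extension of $\C(t)$ of genus zero.

For abelian varieties the dependence on $r$ disappears.  Let $A$ be an
abelian variety over $F=\C(P)$.  It extends to an abelian scheme over
a dense open $U\subseteq P$.  If $f(\P^1)$ meets $U$, pulling back
gives an abelian variety $A_f$ over $\C(t)$.  We say that $A$
\emph{has no constant part} if it has no non-zero homomorphism to an
abelian variety defined over $\C$.

\begin{thm}\label{thm:abelian}
  Suppose that $A$ has no constant part.  For $c$-general $f\in M_d$,
  the map $A(F)\to A_f(L)$ is bijective for every finite extension
  $L$ of $\C(t)$ whose degree $e$ and genus $g$ satisfy
  \begin{equation}\label{eq:abelian}
    2g-2<(d-c-3)e.
  \end{equation}
  In particular, if $f$ is very general and $d\ge3$, then
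  $A_f(L)=A(F)$ for every finite extension $L$ of genus zero.
\end{thm}

Neither strict inequality can be replaced by a weak one, as we show in
Section~\ref{s:heuristics}.  There we also deduce the following from
Theorem~\ref{thm:main}.

\begin{cor}\label{cor:hyp}
  Let $k\ge n+1$.  On a very general hypersurface of bidegree $(d,k)$
  in $\P^1\times\P^n$, every curve of geometric genus $g$ and degree
  $e\ge1$ over $\P^1$ satisfies $2g-2\ge(d-n-1)e$.  If $d\ge n+1$, all
  rational curves on it lie in fibers over $\P^1$.
\end{cor}

The content of these results is their uniformity in $e$.  The theorem
of \cite{GHMS} concerns sections, as does the theorem of Graber and
Starr \cite{GS} that sections of a family of abelian varieties over a
sufficiently general curve extend to the whole base.  The closest
earlier result which is uniform in $e$ is due to Ulmer \cite{U}: a
very general elliptic curve over $\C(t)$ of height at least $3$ has no
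non-zero point in any finite rational extension.  His proof uses the
Jacobian ring of the Weierstrass equation and two explicit first
integrals.  Theorem~\ref{thm:abelian} allows any dimension and any
Mordell--Weil group, and Theorem~\ref{thm:main} allows any fibers.  In
the abelian case, and for $k=n+1$ in the corollary, $X_f$ is not of
general type.  So the geometric Lang conjecture, a proof of which was
recently announced (see \cite[Thm.~3.4]{CFT}), does not apply.

We study differential forms on the total space of a family of curves.
This method goes back to Clemens \cite{Cl}, Ein \cite{E}, and Voisin
\cite{V}, and Lemma~\ref{lem:splitting} is a version of their estimate
for the twisted vertical tangent bundle.  The use of such forms to
force all the multisections into one fixed subvariety is found in
\cite{U}.

Section~\ref{s:heuristics} explains informally why the theorems hold
and gives the examples.  Sections~\ref{s:setup} to \ref{s:proof}
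contain the proofs, and the last section lists some questions which
they leave open.

\section{Heuristics and examples}\label{s:heuristics}

\subsection{}
This subsection is motivation and is not used later.  Suppose that a
section of $X_f$ deforms with $f$.  The first order deformations of
$f$ which do not move $f(t)$ form, as $t$ varies, a sum of copies of
$\OO(-1)$, regardless of $d$.  Differentiating the section maps this
bundle to the vertical tangent bundle of $X$.  If the latter has
degree of order $-d$ in every direction, the map vanishes for large
$d$.  The value of the section at $t$ then depends only on $f(t)$, and
so the section comes from $P$.

For a multisection both degrees are multiplied by $e$, and
differentiation introduces poles at the $2g-2+2e$ ramification points.
When $g=0$ there are fewer than $2e$ of them.  One therefore expects
the threshold in $d$ to rise by at most $2$, however large $e$ is.

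\subsection{}
Theorem~\ref{thm:abelian} is sharp for all $0\le c\le d-2$.  Take
$m=1$ and the elliptic curve $z^2=x^3+x+y$ over $\C(y)$.  Write
$c+1=i+j$ with $1\le i\le d/2$ and $0\le j\le d/2$, and consider
$$f=a+\lambda\,\frac{G_1^2G_2}{G_3^2G_4}.$$
Here $a,\lambda$ are general constants, and $G_1,\dots,G_4$ are
general monic polynomials of degrees $i$, $d-2i$, $j$, $d-2j$.  There
are $2d+1-c$ parameters.  The function $f$ determines them up to
finitely many choices, because $a$ is a critical value.  So these $f$
fill a subvariety of codimension $c$.

If $x_0^3+x_0=-a$, then $(x_0,\sqrt{f-a})$ is a point of $A_f$ whose
field of definition is $L=\C(t,\sqrt{G_2G_4})$.  It does not come from
$A(F)$.  We have $e=2$ and $g=d-c-2$, so the two sides of
\eqref{eq:abelian} are equal.

\subsection{}
Let $X\to P$ be the universal hypersurface of degree $k\ge n+1$ in
$\P^n$, so $r=n-1$.  We claim that it has no pseudosection.
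Otherwise, by \cite{GHS}, the equation
$$\sum_{i=0}^n t^ix_i^k+t^kG(x)=0$$
would have a non-zero solution over $\C(t)$ for a general form $G$ of
degree $k$.  Scale the solution so that its coordinates lie in
$\C[[t]]$ and one is a unit.  The non-zero terms of the sum have
distinct orders modulo $k$, so the sum has order at most $n$.  The
last term has order at least $k$, a contradiction.

Corollary~\ref{cor:hyp} now follows from Theorem~\ref{thm:main}.
Moreover, if $d=r\ge1$, then $X_f$ is given by
$\sum_{i=0}^{n-1}t^iG_i(x)=0$, and a common zero of the $n$ forms
$G_i$ is a section.  For this section and $c=0$, the two sides of
\eqref{eq:main} are equal.

\section{Set up and strategy}\label{s:setup}
We first record the only property of $M_d$ that we need.  Then we
reduce both theorems to a statement about the general member of a
family of multisections.

\subsection{}\label{ss:eval}
Let $B$ be a smooth variety and $\tau:B\to M_d$ a morphism whose
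differential has cokernel of dimension $\le c$ at every point.  Let
$\epsilon:B\times\P^1\to P$ be the evaluation map.  Fix $b\in B$, put
$f=\tau(b)$, and let
$$\VV=(T_bB\otimes\OO)\oplus\OO(2)$$
be the restriction of $T_{B\times\P^1}$ to $\{b\}\times\P^1$.  Write
$\KK$ and $\II$ for the kernel and image of
$d\epsilon:\VV\to f^*T_P$.  Both are vector bundles on $\P^1$.

\begin{lemma}\label{lem:splitting}
  The bundle $\II$ has rank $m$, so $\epsilon$ is dominant.  For every
  $s\ge0$, the bundle $\det\II^*\otimes\bigwedge^s\KK^*$ is a direct
  sum of line bundles of degree at most $s+c-(m+1)d$.
\end{lemma}

\begin{proof}
  By the Euler sequence, $f^*T_P$ is a quotient of $\OO(d)^{m+1}$, and
  $T_fM_d=H^0(f^*T_P)$ has dimension $(m+1)d+m$.  By hypothesis, the
  image of $H^0(\VV)$ in this space has codimension at most $c$.

  If $\II$ had rank $<m$, there would be a non-zero map from $f^*T_P$
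  to a line bundle which kills $\II$.  It is non-zero on some copy of
  $\OO(d)$, so it has rank at least $d+1$ on global sections.  This
  contradicts $c\le d$.

  The bundle $\II$ is globally generated, so $h^0(\II)=\deg\II+m$.
  Since $H^1(\VV)=0$, the space $H^1(\KK)$ is the cokernel of
  $H^0(\VV)\to H^0(\II)$.  Hence
  $$h^1(\KK)\le\deg\II-(m+1)d+c.$$
  Write $\KK^*=\bigoplus\OO(a_i)$.  Then
  $h^1(\KK)=\sum\max(a_i-1,0)$, so a sum of $s$ of the $a_i$ is at
  most $s+h^1(\KK)$.  Subtracting $\deg\II$ gives the bound.
\end{proof}

In particular, the $f$ whose image lies in a given proper closed
subset of $P$ form a set of codimension $>c$.  So for $c$-general $f$,
the abelian variety $A_f$ is defined.  Also, $A(F)$ is finitely
generated by the Lang--N\'eron theorem, and each of its non-zero
elements vanishes on a proper closed subset of $U$.  This proves the
injectivity in Theorem~\ref{thm:abelian}.

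\subsection{}\label{ss:family}
A \emph{family of multisections} consists of a variety $B$, a morphism
$\tau:B\to M_d$, a smooth projective family of connected curves
$q:\CC\to B$, and morphisms $p:\CC\to\P^1$ and $u:\CC\to X$ making
each fiber $C_b$ a multisection of $X_{\tau(b)}$.  Put $h=\pi u$.  We
call the family \emph{large} if the closure of $\tau(B)$ has
codimension at most $c$.

After shrinking $B$, a large family satisfies the hypotheses of
Subsection~\ref{ss:eval}, and we always assume that it does.  Then
$\CC$ is smooth and $h$ is dominant.  A rational map from $\CC$ to a
projective variety is undefined only in codimension $\ge2$, so it
becomes a morphism after shrinking $B$ further.

For Theorem~\ref{thm:abelian} we may assume $r=\dim A\ge1$.  We take
for $X$ a smooth projective compactification of the abelian scheme
over $U$ on which $\pi$ is a morphism.  Points of $A_f$ over finite
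extensions of $\C(t)$ are then multisections of $X_f$.

\begin{prop}\label{prop:family}
  Consider a large family of multisections, and let $Y\subseteq X$ be
  the closure of $u(\CC)$.
  \begin{enumerate}
  \item If \eqref{eq:main} holds, then $Y$ has a map to $W\times P$ as
    in Theorem~\ref{thm:main}, and $Y$ contains a pseudosection.  If
    also $g=0$, then $u(C_b)$ lies in a pseudosection for all $b$ in a
    dense open subset of $B$.
  \item In the situation of Theorem~\ref{thm:abelian}, if
    \eqref{eq:abelian} holds, then $Y$ is the closure of a point of
    $A(F)$.
  \end{enumerate}
\end{prop}

The proposition implies the theorems.  Indeed, by the theory of
Hilbert schemes, all multisections of all $X_f$ occur in countably
many families.  Keep those satisfying the relevant inequality.  By the
proposition and noetherian induction, the base of each is a finite
union of locally closed subvarieties of two kinds.  On those of the
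first kind, the conclusion of the theorem holds at every point.  Those
of the second kind have image of codimension $>c$ in $M_d$, and we
remove the closures of these images.

To prove the proposition, we bound from above the degree of a line
bundle of forms on $\CC$.  We then show that $Y$ supplies forms
violating this bound unless it has the stated shape.

\section{Bounding the degree of a form}\label{s:bound}
Fix a large family.  On a smooth variety dominating $P$, call a form
\emph{divisible} if, on a dense open set, it is locally the wedge
product of the pullback of an $m$-form on $P$ with another form.

\begin{prop}\label{prop:bound}
  Let $\LL$ be a line bundle on $\CC$ with $\deg(\LL|_{C_b})\ge-mde$.
  Suppose that there is a non-zero map
  $\theta:\LL\to\Omega^{m+s}_\CC$ whose values are divisible forms.
  Then
  $$2g-2\ge(d-c-s-2)e.$$
\end{prop}

\begin{proof}
  Let $b$ be general and $C=C_b$.  The morphism
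  $(q,p):\CC\to B\times\P^1$ induces a map
  $p^*\VV^*\to\Omega^1_\CC|_C$ of bundles of the same rank.  The
  divisor of its determinant is the ramification divisor $R$ of
  $p|_C$, which has degree $2g-2+2e$.  Locally on $C$, the map is
  diagonal in suitable bases, and the product of the diagonal entries
  is an equation for $R$.  Hence, for every $j$,
  $$\Omega^j_\CC|_C(-R)\subseteq p^*{\textstyle\bigwedge^j}\VV^*.$$
  Thus $\theta$ gives a non-zero map
  $\LL|_C(-R)\to p^*\bigwedge^{m+s}\VV^*$.

  The exact sequence $0\to\II^*\to\VV^*\to\KK^*\to0$ identifies
  $\det\II^*\otimes\bigwedge^s\KK^*$ with the subbundle
  $\det\II^*\wedge\bigwedge^s\VV^*$ of $\bigwedge^{m+s}\VV^*$.  At the
  generic point of $\P^1$ we have $\II^*=f^*\Omega^1_P$.  By
  divisibility, our map therefore lands in the pullback of this
  subbundle generically, and so everywhere.  Now
  Lemma~\ref{lem:splitting} gives
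  $$-mde-(2g-2+2e)\le\deg\LL|_C(-R)\le\bigl(s+c-(m+1)d\bigr)e.$$
  This rearranges to the assertion.
\end{proof}

\section{Constructing forms}\label{s:forms}
We have two sources of line bundles $\LL$.  The first is the canonical
bundle of a fibration whose fibers are not uniruled.  A point counts
as not uniruled.

\begin{prop}\label{prop:gap}
  Let $\psi:Z\to P$ be a surjective morphism from a smooth projective
  variety, and put $H=\psi^*\OO(1)$.  Suppose that no component of a
  general fiber is uniruled.  Then either $K_Z+mH$ is
  pseudo-effective, or $Z$ is birational over $P$ to a product
  $W\times P$.
\end{prop}

We use three standard results.
\begin{enumerate}
\item[(a)] Let $(Z,\Delta)$ be a projective $\Q$-factorial klt pair
  with $K_Z+\Delta$ not pseudo-effective.  Then a
  $(K_Z+\Delta)$-minimal model program ends with a Mori fiber space
  \cite[Cor.~1.3.3]{BCHM}.
\item[(b)] Let $V$ be normal, $S\subset V$ a prime divisor, and $E$ an
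  effective $\Q$-divisor not containing $S$.  Suppose that $K_V+S+E$
  is $\Q$-Cartier.  Its pullback to the normalization $S^\nu$ is
  $\Q$-linearly equivalent to $K_{S^\nu}+E'$ with $E'$ effective.
  Moreover, $E'$ is zero wherever $V$ and $S$ are smooth and $E$ is
  zero \cite[4.2, 4.5]{K13}.
\item[(c)] Let $\Gamma$ be a complete curve in the smooth locus of a
  projective variety $V$, with $K_V\cdot\Gamma<0$.  Then a rational
  curve passes through every point of $\Gamma$ \cite{MM}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
  Suppose that $K_Z+mH$ is not pseudo-effective.  Since $|H|$ has no
  base points, there is an effective $\Delta\sim_\Q mH$ with
  $(Z,\Delta)$ klt.  By (a), we get a birational contraction
  $\phi:Z\ratto Z'$ and a morphism $w:Z'\to W$ with connected fibers
  of positive dimension.  The pair $(Z',\phi_*\Delta)$ is
  $\Q$-factorial and klt.  With $H'=\phi_*H$, the divisor
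  $-(K_{Z'}+mH')$ is ample over $W$.

  We first show that $(w,\psi):Z'\ratto W\times P$ is generically
  finite onto its image.  This is clear if $\dim Z=m$, so assume
  $\dim Z>m$.  Choose a general point $z\in Z'$.  Near $z$, the map
  $\phi^{-1}$ is an isomorphism and $\psi$ is smooth.  Choose $m$
  hyperplanes meeting transversally at $\psi(z)$, pull them back to
  $Z$, and push them forward to $Z'$.  We obtain effective
  $\Q$-Cartier divisors $D_1,\dots,D_m\sim H'$ which are smooth and
  transverse at $z$.

  Let $V_i$ be the normalization of the component of
  $D_1\cap\dots\cap D_i$ through $z$, with $V_0=Z'$.  We claim that
  $$(K_{Z'}+D_1+\dots+D_i)|_{V_i}\sim_\Q K_{V_i}+E_i,$$
  where $E_i$ is effective and misses $z$.  This is clear for $i=0$.
  Given it for $i$, write $D_{i+1}|_{V_i}=S+E$, where $S$ is the prime
  divisor through $z$, and $E$ is effective and misses $z$.  Applying
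  (b) to $K_{V_i}+S+(E+E_i)$ gives the claim for $i+1$.

  The variety $V=V_m$ is birational to a component of a general fiber
  of $\psi$.  It is finite over $Z'$, so $-(K_V+E_m)$ is ample over
  $W$.  Suppose that the general fiber of $V\to w(V)$ has positive
  dimension.  Cutting it by general very ample divisors, we find a
  complete curve $\Gamma$ through a general point of $V$ which avoids
  the singular locus, is not contained in $E_m$, and is contracted by
  $w$.  Then
  $$K_V\cdot\Gamma\le(K_V+E_m)\cdot\Gamma<0.$$
  By (c), $V$ is uniruled, contrary to hypothesis.  So $w|_V$ is
  generically finite onto its image.  Some fiber of $(w,\psi)$ thus
  has an isolated point, and $(w,\psi)$ is generically finite onto its
  image.

  Now let $\hat Z$ be a common resolution of $Z$ and $Z'$.  Let $\Phi$
  and $\Phi'$ be the fibers of $\hat Z$ and $Z'$ over a general point
  of $W$.  By what we just proved, $1\le\dim\Phi\le m$, and $H|_\Phi$
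  is nef and big.  The push-forward of $K_\Phi+mH$ to $\Phi'$ is the
  restriction of $K_{Z'}+mH'$, which is anti-ample.  Hence
  $H^0(\Phi,K_\Phi+iH)=0$ for $1\le i\le m$.

  We conclude with the Hilbert polynomial argument familiar from
  \cite{KO}.  The polynomial $\chi(i)=\chi(\Phi,K_\Phi+iH)$ has degree
  $\dim\Phi$.  By Kawamata--Viehweg vanishing, it is zero at
  $i=1,\dots,m$.  So $\dim\Phi=m$ and
  $$\chi(i)=(H|_\Phi)^m\,\frac{(i-1)\cdots(i-m)}{m!}.$$
  Putting $i=0$ and using Serre duality gives
  $(H|_\Phi)^m=\chi(\OO_\Phi)$.  The variety $\Phi'$ carries a klt
  pair with anti-ample log canonical divisor.  It therefore has
  rational singularities, and $H^j(\OO_{\Phi'})=0$ for $j>0$.  Thus
  $\chi(\OO_\Phi)=1$.  So $\Phi\to P$ has degree one, and
  $\hat Z\to W\times P$ is birational.
\end{proof}

The second source is special to abelian varieties.  It gives forms of
degree $m+1$ in every relative dimension.

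\begin{prop}\label{prop:abelian}
  Let $A$ have no constant part, and let $X$ be as in
  Subsection~\ref{ss:family}.  If $Y\subseteq X$ is a subvariety
  dominating $P$ with $\dim Y>m$, then there is a divisible form
  $$\eta\in H^0\bigl(X,\Omega^{m+1}_X\otimes\pi^*\OO(m)\bigr)$$
  whose pullback to the smooth locus of $Y$ is non-zero.
\end{prop}

\begin{proof}
  Put $n=m+r$, $N=\pi^*\OO(m)$, and $\RR=R^{r-1}\pi_*K_X$.  Since $A$
  has no constant part, the Albanese map of $X$ is constant on general
  fibers.  It factors rationally through $P$, so $H^1(\OO_X)=0$.

  Koll\'ar proved that $H^i(P,R^j\pi_*K_X\otimes\OO(a))=0$ for
  $i,a>0$ \cite[Thm.~2.1]{K86a}, and that the Leray spectral sequence
  for $K_X$ degenerates \cite[Thm.~3.1]{K86b}.  The first result gives
  $H^i(\RR(m-i))=0$ for $0<i<m$.  By the second, $H^m(\RR)$ is a
  subquotient of $H^{n-1}(K_X)=H^1(\OO_X)^*=0$.  So $\RR$ is
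  $m$-regular, and $\RR(m)$ is globally generated.  The first result
  also gives $H^{r-1}(X,K_X\otimes N)=H^0(P,\RR(m))$.  For general
  $y\in U$, restriction is therefore a surjection
  \begin{equation}\label{eq:restriction}
    H^{r-1}(X,K_X\otimes N)\longrightarrow H^{r-1}(X_y,K_{X_y}).
  \end{equation}

  We turn these classes into holomorphic forms by the Bochner method,
  as in \cite{T}.  Fix a K\"ahler form $\omega$ on $X$, and give $N$
  the pullback of the Fubini--Study metric.  At a point of $X$, choose
  a unitary coframe $dz_1,\dots,dz_n$ diagonalizing the curvature,
  with eigenvalues $\lambda_j\ge0$.  Let $\beta$ be a harmonic
  $N$-valued $(n,r-1)$-form, written at that point as
  $$\beta=\sum_{|J|=r-1}\beta_J\,
    dz_1\wedge\dots\wedge dz_n\wedge d\bar z_J.$$
  With $D'$ the $(1,0)$-part of the Chern connection, the
  Bochner--Kodaira--Nakano identity reads
  $$0=\|D'^*\beta\|^2+
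    \int_X\sum_J\Bigl(\sum_{j\in J}\lambda_j\Bigr)|\beta_J|^2.$$
  Both terms must vanish.

  Since $D'^*=-*\bar\partial\,*$, the form $\eta=*\beta$ is a
  holomorphic $N$-valued $(m+1)$-form.  Also, $\beta$ is a non-zero
  constant times $\omega^{r-1}\wedge\eta$.  Where $\pi$ is smooth,
  exactly $m$ eigenvalues are positive, say
  $\lambda_1,\dots,\lambda_m$, and $dz_1,\dots,dz_m$ span
  $\pi^*\Omega^1_P$.  Then $\beta_J=0$ whenever $J$ meets
  $\{1,\dots,m\}$.  The term of $\eta$ coming from $\beta_J$ is a
  multiple of the product of the $dz_j$ with $j\notin J$.  So $\eta$
  is divisible wherever $\pi$ is smooth.

  Dividing $\eta$ by a generator of $K_P(m)$ at $y$ gives a
  holomorphic $1$-form $\alpha$ on $X_y$.  Up to a non-zero constant,
  \eqref{eq:restriction} sends the class of $\beta$ to that of
  $\omega^{r-1}\wedge\alpha$.  By surjectivity and the hard Lefschetz
  theorem, every holomorphic $1$-form on $X_y$ arises in this way.

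  Finally, let $x$ be a general point of $Y$, and $y=\pi(x)$.  The map
  $T_xY\to T_yP$ is surjective, and its kernel contains a vector
  $\xi\ne0$.  Since $X_y$ is an abelian variety, we can choose $\eta$
  with $\alpha(\xi)\ne0$.  Then $\eta$ is non-zero on
  $\bigwedge^{m+1}T_xY$.
\end{proof}

\section{Deducing the theorems}\label{s:proof}
By Section~\ref{s:setup}, only Proposition~\ref{prop:family} remains
to be proved.  Fix a large family.  Both parts rest on the following
consequence of the last two sections.

\begin{cor}\label{cor:product}
  Let $\psi:Z\to P$ be as in Proposition~\ref{prop:gap}, with
  $\dim Z=m+s$, and let $v:\CC\ratto Z$ be a dominant rational map
  over $P$.  If $2g-2<(d-c-s-2)e$, then $Z$ is birational over $P$ to
  $W\times P$, with $W$ not uniruled.
\end{cor}

\begin{proof}
  Shrink $B$ so that $v$ is a morphism.  Suppose that $K_Z+mH$ is
  pseudo-effective.  A general $v(C_b)$ lies in no given divisor, so
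  every pseudo-effective class has non-negative degree on $C_b$.  Since
  $H$ has degree $de$ on $C_b$, the bundle $\LL=v^*K_Z$ has degree at
  least $-mde$.

  The natural map $\LL\to\Omega^{m+s}_\CC$ is non-zero because $v$ is
  dominant.  Its values are divisible, because forms of top degree on
  $Z$ are.  This contradicts Proposition~\ref{prop:bound}.  Hence
  Proposition~\ref{prop:gap} gives the product decomposition, and $W$
  is birational to a general fiber of $\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
  By Lemma~\ref{lem:splitting}, $Y$ dominates $P$.

  (1) Resolve $Y$ and take its relative maximal rationally connected
  fibration over $P$.  This is a dominant rational map $Y\ratto Z$
  over $P$ with rationally connected general fiber, where $Z$ is
  smooth and projective \cite[IV.5]{K96}.  No component of a general
  fiber of $Z\to P$ is uniruled \cite[Cor.~1.4]{GHS}.  Since
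  $\dim Z\le m+r$, Corollary~\ref{cor:product} applies.  Thus a
  suitable resolution $\tilde Y$ of $Y$ has a morphism
  $\tilde Y\to W\times P$ over $P$ with rationally connected general
  fiber, where $W$ is smooth, projective, and not uniruled.

  For $a$ in a dense open subset of $W$, the fiber $\tilde Y_a$ is
  irreducible, maps birationally onto its image in $X$, and has
  rationally connected general fiber over $P$.  Its image is therefore
  a pseudosection.

  Now suppose $g=0$.  After shrinking $B$, the map $u$ lifts to a
  dominant morphism $\CC\to\tilde Y$.  Since $W$ is not uniruled, the
  dominant morphism $\CC\to W$ contracts the rational curves $C_b$.
  So a general $C_b$ maps into a general $\tilde Y_a$, and $u(C_b)$
  lies in a pseudosection.

  (2) Suppose $\dim Y>m$.  Proposition~\ref{prop:abelian} gives a form
  $\eta$, and $u^*\eta\ne0$ because $\CC$ dominates $Y$.  So $u^*\eta$
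  is a non-zero map
  $$h^*\OO(-m)\longrightarrow\Omega^{m+1}_\CC$$
  with divisible values.  Its source has degree $-mde$ on $C_b$.
  Proposition~\ref{prop:bound} with $s=1$ contradicts
  \eqref{eq:abelian}.

  Hence $\dim Y=m$.  Apply Corollary~\ref{cor:product} with $s=0$ to a
  resolution of $Y$.  It shows that $Y\to P$ is birational, so $Y$ is
  the closure of a point of $A(F)$.
\end{proof}

Theorems~\ref{thm:main} and \ref{thm:abelian} are now proved.

\section{Further speculation}
Our exceptional sets are countable unions, and could in principle
contain every $f$ with algebraic coefficients.  It seems likely that
when $A$ is defined over $\overline\Q(P)$, the last assertion of
Theorem~\ref{thm:abelian} holds for many $f$ defined over
$\overline\Q$.  The argument above does not show this.

For rational curves, Theorem~\ref{thm:main} applies when $d\ge r+2$,
and its conclusion can fail when $d=r$.  For $r=1$, the elliptic
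example of Section~\ref{s:heuristics} shows that it can also fail when
$d=r+1$.  We do not know what happens for $d=r+1$ when $r\ge2$.

Finally, the theorems say nothing about the geometry inside a
pseudosection.  In particular, they do not decide whether a very
general conic bundle over $\P^2$ with discriminant of large degree has
a rational multisection.  See \cite{DJR} for that problem in degree
two.

\end{document}
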